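\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\def\H{\mathcal{H}}
\def\R{\mathbb{R}}
\def\V{\mathbb{V}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\g{\gamma}
\def\a{\alpha}
\def\b{\beta}
\def\e{\varepsilon}
\def\k{\kappa}
\def\s{\sigma}
\def\om{\omega}
\def\vphi{\varphi}
\def\La{\Lambda}
\def\pa{\partial}
\def\dist{{\rm dist}}
\def\Div{{\rm div}\,}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Separated sets in Gauss space]{Separated sets in Gauss space:\\ sharp concentration and rigidity}
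\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the Gaussian volumes of $q$ sets can be when their mutual distances are bounded from below by the edge lengths of a given simplex. The optimal sets are the normal cones at the vertices of a translate of the simplex, and there are no other equality cases. For two sets this is the Gaussian concentration inequality. As the simplex shrinks to a point, we obtain the Gaussian multi-bubble inequality and its extension to unequal surface tensions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The Gaussian isoperimetric theorem is most often used in its integrated form: two sets of given Gaussian volumes cannot be farther apart than two opposite half-spaces. The same question can be asked for any number of sets. With equal distances, it amounts to computing Gromov's \emph{separation distance} \cite[Chapter $3\frac12$]{Gromov} of the Gauss space. To our knowledge, no sharp answer was available for three or more sets. Only the limit of equal and vanishing distances was understood, through the multi-bubble theorem of Milman and Neeman \cite{MN1}. For two sets the infinitesimal statement can be integrated along neighborhoods. For three sets this argument is no longer available, because neighborhoods of separated sets do not form a partition.

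We solve the problem for any number of sets, for all volumes, and for all mutual distances that can be realized by points of a Euclidean space. The bound does not depend on the ambient dimension. When the distances are those of a non-degenerate simplex, we also prove \emph{rigidity}: equality forces the sets to be the model ones, up to a rotation.

Section \ref{section known} recalls what is known. Section \ref{section model intro} describes the optimal configurations, and section \ref{section results} contains the main results, Theorems \ref{thm main} and \ref{thm rigidity}. In section \ref{section tensions} we state an application to clusters. Section \ref{section strategy} outlines the proof and the origin of its ingredients.

\subsection{Gaussian concentration and the multi-bubble theorem}\label{section known}
We write $\vphi(x)=(2\pi)^{-n/2}e^{-|x|^2/2}$ and $\g(A)=\int_A\vphi$ for $A\subset\R^n$, whatever the dimension $n$. We also set $\Phi(t)=\int_{-\infty}^t\vphi$ for $t\in\R$.

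\begin{theoremletter}[Borell \cite{Borell}, Sudakov and Tsirelson \cite{ST}]\label{thm A}
If $A_1,A_2\subset\R^n$ are Borel sets of positive volume at distance at least $r>0$, then
$\Phi^{-1}(\g(A_1))+\Phi^{-1}(\g(A_2))\le-r$.
\end{theoremletter}

Ehrhard \cite{Ehrhard} proved Theorem \ref{thm A} by symmetrization. Equality cases and stability for the corresponding perimeter inequality are treated in \cite{CK,CFMP,BBJ}. Cagnetti, Colombo, De Philippis and Maggi \cite{CCDM} characterized, in terms of essential connectedness, when Ehrhard's perimeter inequality itself is rigid. Their work, whose stated motivation is the explicit identification of minimizers, was the starting point of this paper. Ehrhard's symmetrization replaces sections with half-lines, and so it is tied to the case of two sets. For several sets, the following theorem was obtained by a different method.

\begin{theoremletter}[Milman and Neeman \cite{MN1}]\label{thm B}
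Let $2\le q\le n+1$. Among partitions of $\R^n$ into $q$ sets of prescribed positive Gaussian volumes, the total Gaussian perimeter is minimized exactly by the Voronoi partitions of $q$ equidistant points.
\end{theoremletter}

The Euclidean and spherical counterparts of Theorem \ref{thm B} were studied in \cite{MN2,MN3}, and solutions of the remaining cases have appeared in the recent preprints \cite{Wang,Pre1,Pre2,Pre3}. The regular simplex has also just been shown to be extremal for Gaussian maxima \cite{Mulgund}. These results concern perimeters or jointly Gaussian vectors. For arbitrary sets at positive distances, the concentration estimates we know of are not sharp in the Gauss space. They come from Theorem \ref{thm A} or from higher eigenvalues of the Laplacian; see \cite{CGY,FS,GH}.

\subsection{The separation problem and its model solutions}\label{section model intro}
Given distinct points $c=(c_1,\dots,c_q)$ in a Euclidean space, we set
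\[
c_{ij}=c_i-c_j\,,\qquad d_{ij}=|c_i-c_j|\,.
\]
A family $A=(A_1,\dots,A_q)$ of Borel subsets of $\R^n$ is \emph{$c$-separated} if
\[
|x-y|\ge d_{ij}\qquad\text{whenever $x\in A_i$, $y\in A_j$ and $i\ne j$}.
\]
We call $c$ a \emph{simplex} if it consists of $q$ affinely independent points of $\R^{q-1}$. In this case we define, for $z\in\R^{q-1}$,
\[
C_i=\big\{x\in\R^{q-1}:\la c_{ij},x\ra\ge0\ \text{ for all $j\neq i$}\big\}\,,\qquad K_i(z)=C_i+c_i+z\,.
\]
The cones $C_i$ partition $\R^{q-1}$ up to null sets. The set $K_i(z)$ consists of the points whose nearest point in the convex hull of $c_1+z,\dots,c_q+z$ is the vertex $c_i+z$. If $x\in K_i(z)$ and $y\in K_j(z)$, then $\la c_{ij},x-y\ra\ge d_{ij}^2$. Hence the sets $K_i(z)$ are $c$-separated, and so are the cylinders over them in any higher dimension.

\subsection{The sharp inequality and its equality cases}\label{section results}
Our first theorem says that no $c$-separated family can do better than these models.

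\begin{theorem}\label{thm main}
Let $n\ge1$, $q\ge2$, and let $c$ be a simplex. If $A_1,\dots,A_q\subset\R^n$ are $c$-separated and have positive volume, then there exists $z\in\R^{q-1}$ such that
\begin{equation}\label{main inequality}
\g(A_i)\le\g(K_i(z))\qquad\text{for every $i=1,\dots,q$}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm rigidity}
Let $c$ be a simplex, let $z\in\R^{q-1}$, and let $A_1,\dots,A_q\subset\R^n$ be $c$-separated. The following statements are equivalent:
\begin{enumerate}
\item[(i)] $\g(A_i)\ge\g(K_i(z))$ for every $i$;
\item[(ii)] $n\ge q-1$ and, after one orthogonal transformation of $\R^n$, every $A_i$ coincides with $K_i(z)\times\R^{n-q+1}$ up to a null set.
\end{enumerate}
\end{theorem}

For $q=2$ these statements reduce to Theorem \ref{thm A} and its equality cases. For equal distances they give an explicit bound.

\begin{corollary}\label{cor equal}
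If the Borel sets $A_1,\dots,A_q\subset\R^n$ have mutual distances at least $r>0$, then
\[
\Big(\prod_{i=1}^q\g(A_i)\Big)^{1/q}\le\int_\R\Phi\Big(t-\frac r{\sqrt2}\Big)^{q-1}\vphi(t)\,dt\,.
\]
Equality can be attained if and only if $n\ge q-1$.
\end{corollary}

\begin{remark}
Affinely dependent points $c_i$ are covered by Theorem \ref{thm general}. Moreover, preimages of separated sets under a $1$-Lipschitz map are separated. Therefore \eqref{main inequality} also holds, with $\mu(A_i)$ on the left-hand side, for every $1$-Lipschitz image $\mu$ of a standard Gaussian measure. By Theorem \ref{thm caffarelli} below, this includes the probability measures with a log-concave density with respect to $\g$.
\end{remark}

\subsection{Clusters with unequal surface tensions}\label{section tensions}
Let $E=\{E_i\}_{i=1}^q$ be a partition of $\R^n$ into sets of locally finite perimeter, with reduced boundaries $\pa^*E_i$ (see \cite{Maggi}). The Gaussian energy of $E$ with surface tensions $d_{ij}$ is
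\[
P_c(E)=\sum_{i<j}d_{ij}\int_{\pa^*E_i\cap\pa^*E_j}\vphi\,d\H^{n-1}\,.
\]
Energies of this type describe immiscible fluids; see \cite{Lawlor} for the Euclidean double bubble. Letting the simplex shrink in Theorem \ref{thm main}, we obtain the following result.

\begin{theorem}\label{thm tensions}
Let $c$ be a simplex and let $E$ be a partition as above with $\g(E_i)>0$ for every $i$. Then there is $z\in\R^{q-1}$ with $\g(C_i+z)=\g(E_i)$ for every $i$, and
\[
P_c(E)\ge P_c\big(\{C_i+z\}_{i=1}^q\big)\,.
\]
\end{theorem}

For a regular simplex this is the inequality in Theorem \ref{thm B}, here proved without the regularity theory for minimizing clusters. For $q=3$ it covers all tensions that satisfy the strict triangle inequalities. We do not characterize the equality cases of Theorem \ref{thm tensions}.

\subsection{Outline of the proof}\label{section strategy}
The overall scheme is the maximum principle of \cite{MN1}. One takes a configuration that violates the inequality as much as possible, and compares its variations with those of the model. We also borrow from \cite{MN1} the idea of moving the interface between the $i$-th and $j$-th set by a difference $\a_i-\a_j$, averaging over $\a$, and testing with translations. Variations of the underlying simplex appear, for spherical clusters, in \cite{MN3}.

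In our problem the sets are separated by thick walls, and no regularity theory is at hand. We encode each wall by a signed distance function $f_{ij}=-f_{ji}$. Competitors are built by adding to the $f_{ij}$ a small Gaussian noise, in new variables, with the covariance of the simplex. The main estimate, Proposition \ref{prop noise}, says that this costs nothing to first order. Along the walls this follows from the log-concavity of Gaussian needles \cite{Klartag}. Where two walls of $A_i$ meet, the separation between the \emph{other} two sets forces a corner at least as sharp as in the model. This is exactly the sign needed in a Gaussian interpolation in the style of Slepian \cite{Slepian}. The new variables are removed by localization \cite{GM,FG} and Caffarelli's contraction theorem. Finally, we let the simplex vary as well, which forces the graph of contacts between the sets to be connected.

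\section{Notions from convexity and Geometric Measure Theory}

\subsection{General notation}
For a family $A$ we write $\g(A)=(\g(A_1),\dots,\g(A_q))$. For $\xi\in\R^q$ we set $\xi_{ij}=\xi_i-\xi_j$, and we let $\V=\{\xi\in\R^q:\sum_i\xi_i=0\}$. The \emph{Laplacian with weights} $a_{ij}=a_{ji}\ge0$ is the operator $L:\R^q\to\V$ given by
\[
(L\xi)_i=\sum_{j\ne i}a_{ij}\,\xi_{ij}\,,\qquad\text{so that}\qquad\la\xi,L\xi\ra=\sum_{i<j}a_{ij}\,\xi_{ij}^2\,.
\]
Inverses of Laplacians, and inequalities between them, are understood on $\V$.

A $c$-separated family of non-empty sets is \emph{maximal} if
\begin{equation}\label{maximal}
A_i=\big\{x:\dist(x,A_j)\ge d_{ij}\text{ for all $j\ne i$}\big\}\qquad\text{for every $i$}.
\end{equation}
Every $c$-separated family of non-empty sets is contained in a maximal one: it suffices to replace $A_1,\dots,A_q$, one after the other, by the right-hand side of \eqref{maximal}. We shall often use the following observation:
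\begin{equation}\label{admissible}
\begin{gathered}
\text{if $g_{ij}=-g_{ji}$ are $1$-Lipschitz functions, then the sets}\\
\text{$\{g_{ij}\ge d_{ij}/2\ \text{ for all $j\neq i$}\}$, $i=1,\dots,q$, are $c$-separated.}
\end{gathered}
\end{equation}

\subsection{Log-concave measures and reduction of the dimension}
Marginals of log-concave functions are log-concave \cite{Prekopa}. Finite log-concave measures are closed under weak convergence, and each has a log-concave density on the affine hull of its support \cite{Borell2}. We also need the following result.

\begin{theoremletter}[Caffarelli \cite{Caffarelli}]\label{thm caffarelli}
If $\mu=e^{-V}\g$ is a probability measure on $\R^k$, with $V:\R^k\to\R\cup\{+\infty\}$ convex, then $\mu$ is the image of $\g$ under a $1$-Lipschitz map.
\end{theoremletter}

The next lemma is a variant of the localization arguments in \cite{GM,FG}.

\begin{lemma}\label{lemma dimension}
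If $A$ is $c$-separated in $\R^n$ and $\e>0$, then there is a $c$-separated family $A'$ of closed subsets of $\R^q$ with $\g(A_i')\ge\g(A_i)-\e$ for every $i$.
\end{lemma}

\begin{proof}
We may assume that the sets $A_i$ are closed. Consider the probability measures $\mu$ supported in $\overline{B}_R$ such that $e^{|x|^2/2}\mu$ is log-concave and $\mu(A_i)\ge\g(A_i)-\e$ for every $i$. They form a weakly compact class, which is non-empty for $R$ large. Choose $\mu$ in this class whose barycenter has the largest norm, and let $k$ be the dimension of its support.

If $k\ge q+1$, the ham sandwich theorem gives a hyperplane that bisects $\mu$ and its $q$ restrictions to the sets $A_i$. The two normalized halves of $\mu$ belong to the class. Their barycenters are distinct and average to that of $\mu$, which is a contradiction. Hence $k\le q$. By Theorem \ref{thm caffarelli}, $\mu$ is the image of $\g$ under a $1$-Lipschitz map $T:\R^q\to\R^n$. We take $A_i'=T^{-1}(A_i)$.
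\end{proof}

\subsection{Transport rays}
Let $n\ge2$, let $S\subset\R^n$ be a non-empty closed null set, and let $f$ be a $1$-Lipschitz function with $|f|=\dist(\cdot,S)$. Given $\om=(m_\om,e_\om)\in S\times S^{n-1}$, we set $\om(\tau)=m_\om+\tau e_\om$. The set $\{\tau:f(\om(\tau))=\tau\}$ is a closed interval containing $0$. We denote its interior by $I_\om$, and call $\om$ a \emph{ray} if $I_\om\neq\emptyset$. The segments $\om(I_\om)$ are pairwise disjoint and cover almost all of $\R^n$. On $\om(I_\om)$ the function $f$ is differentiable with $\nabla f=e_\om$, and $m_\om$ is the unique nearest point of $S$. The needle decomposition of Lebesgue measure reads as follows.

\begin{theoremletter}[Klartag \cite{Klartag}; see also \cite{CFM}]\label{thm needles}
There are a measure $\s$ on the set of rays and smooth positive functions $J_\om$ on $I_\om$, with $J_\om^{1/(n-1)}$ concave, such that for every Borel function $g\ge0$
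\[
\int_{\R^n}g\,d\g=\int d\s(\om)\int_{I_\om}g(\om(\tau))\,h_\om(\tau)\,d\tau\,,\qquad\text{where}\quad h_\om(\tau)=J_\om(\tau)\,\vphi(\om(\tau))\,.
\]
\end{theoremletter}

Since $J_\om$ is log-concave,
\begin{equation}\label{needle concavity}
(\log h_\om)''\le-1\qquad\text{on $I_\om$}.
\end{equation}
If $0<\tau'<\tau\in I_\om$, then $J_\om(\tau)\le(\tau/\tau')^{n-1}J_\om(\tau')$ and $(\log J_\om)'(\tau)\le(n-1)/\tau$. Fix $d>0$ and set
\[
H(\om)=\sup\big\{(1+|\om(\tau)|)\,h_\om(\tau):\tau\in I_\om\cap[d/4,d]\big\}\,,
\]
with $H(\om)=0$ if this set is empty. When $H(\om)\neq0$ we have $H(\om)\le C\int_{d/8}^{d/4}e^{C|\om(\tau)|}h_\om(\tau)\,d\tau$. Therefore
\begin{equation}\label{domination}
H\in L^1(\s)\,,\qquad (\log h_\om)'(\tau)\le C\,(1+|\om(\tau)|)\quad\text{for $\tau\in I_\om\cap[d/4,d]$}.
\end{equation}

\subsection{The model function}\label{section model}
For $c_1,\dots,c_q\in\R^N$ and $w,p\in(0,\infty)^q$ we define
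\begin{equation}\label{def M}
M_c(w)=\int_{\R^N}\min_{i}\,w_i\,\vphi(x+c_i)\,dx\,,\qquad F_c(p)=\inf_{w\in(0,\infty)^q}\frac{w\cdot p}{M_c(w)}\,.
\end{equation}
These quantities do not change if we move $c$ rigidly or increase $N$. The function $M_c(w)$ is continuous in $(c,w)$, concave and one-homogeneous in $w$, and satisfies $0<M_c(w)\le\min_iw_i$. By the last bound the infimum in \eqref{def M} is attained. The minimizers with $\max_iw_i=1$ stay in a compact subset of $(0,\infty)^q$, locally uniformly in $(c,p)$. Hence $F_c(p)$ is continuous in $(c,p)$ and strictly increasing in each $p_i$.

Now let $c$ be a simplex. There is a unique point $z=z(w)$ at which the numbers $w_i\vphi(z+c_i)$ all agree, and every $z\in\R^{q-1}$ arises in this way. The minimum in \eqref{def M} is attained by the index $i$ exactly on $C_i+z$. Thus $M_c(w)$ is smooth in $(c,w)$, and
\begin{equation}\label{gradient M}
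\pa_iM_c(w)=\g(K_i(z))\,.
\end{equation}
We introduce the positive numbers
\[
\hat\pi_{ij}=\hat\pi_{ji}=\int_{(C_i\cap C_j)+z}w_i\,\vphi(x+c_i)\,d\H^{q-2}(x)\,,
\]
and the Laplacian $\hat L$ with weights $\hat\pi_{ij}/d_{ij}$. It is positive definite on $\V$. When each $w_i$ is replaced by $w_i(1+s\xi_i)$, the facet $(C_i\cap C_j)+z$ moves into $C_i+z$ with speed $\xi_{ij}/d_{ij}$. This gives the first of the two formulas
\begin{equation}\label{hessian M}
\sum_{i,j}w_i\xi_i\,w_j\xi_j\,\pa_{ij}M_c(w)=-\la\xi,\hat L\xi\ra\,,\qquad
\frac d{ds}M_{c(s)}(w)=-\sum_{i<j}\hat\pi_{ij}\,\dot d_{ij}\,.
\end{equation}
The second holds along any smooth path of simplices, and is of the type used by Csik\'os \cite{Csikos} for unions of balls. To check it, write the derivative as $\sum_iw_i\int_{C_i+z}\la\dot c_i,\nabla\vphi(x+c_i)\ra\,dx$ and apply the divergence theorem.

\begin{lemma}\label{lemma model}
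Let $c$ be a simplex, $p\in(0,\infty)^q$ and $\La=F_c(p)$. Let $w$ be a minimizer in \eqref{def M}, and write $M=M_c(w)$.
\begin{enumerate}
\item[(a)] We have $p=\La\nabla M_c(w)$. The function $F$ is differentiable at $(c,p)$, and along smooth paths
\[
\frac d{ds}\log F_{c(s)}(p(s))=\frac{w\cdot\dot p}{\La M}+\frac1M\sum_{i<j}\hat\pi_{ij}\,\dot d_{ij}\,.
\]
\item[(b)] If $p'$ is close to $p$ and $F_c(p')\le\La$, then
\begin{equation}\label{touching}
w\cdot(p'-p)\le\frac1{2\La}\,\la\zeta,\hat L^{-1}\zeta\ra+C\,|p'-p|^3\,,
\end{equation}
where $\zeta$ is the orthogonal projection on $\V$ of the vector with entries $w_i(p'_i-p_i)$.
\item[(c)] If $\sum_ip_i\le1$, then $\sum_{i<j}\hat\pi_{ij}\,d_{ij}\ge M\log\La$.
\end{enumerate}
\end{lemma}

\begin{proof}
The identity in (a) is the first order condition for $w$. By \eqref{hessian M} the minimizer is unique up to a factor, so the rest of (a) follows from the envelope theorem.

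To prove (b), let $w^\xi_i=w_i(1+\xi_i)$ for $\xi\in\V$ with $\min_i\xi_i>-1$. Every positive vector is a multiple of some $w^\xi$. Hence the convex function
\[
\xi\mapsto w^\xi\cdot p'-\La M_c(w^\xi)=w\cdot(p'-p)+\la\xi,\zeta\ra+\frac\La2\la\xi,\hat L\xi\ra+O(|\xi|^3)
\]
has a non-positive infimum. For $p'$ close to $p$ this infimum equals $w\cdot(p'-p)-\frac1{2\La}\la\zeta,\hat L^{-1}\zeta\ra+O(|\zeta|^3)$.

For (c), note that $\min_ie^{\xi_i}\vphi(x+tc_i)$ is log-concave in $(x,\xi,t)$. By Pr\'ekopa's theorem,
\[
\log\sum_ie^{\xi_i}p_i-\log M_{tc}(e^{\xi_1},\dots,e^{\xi_q})
\]
is convex in $(\xi,t)$. Its infimum in $\xi$, which is $\log F_{tc}(p)$, is then convex in $t$. At $t=0$ it equals $\log\sum_ip_i\le0$. Its derivative at $t=1$ is therefore at least $\log\La$, and we conclude by (a).
\end{proof}

By \eqref{gradient M} and Lemma \ref{lemma model}(a), Theorem \ref{thm main} will follow once we prove that
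\begin{equation}\label{F le 1}
F_c(\g(A))\le1
\end{equation}
for every simplex $c$ and every $c$-separated family $A$ of sets of positive volume.

\section{The sharp inequality and the rigidity of its equality cases}

In section \ref{section walls} we describe the walls of a maximal family. In sections \ref{section first} and \ref{section second} we compute the first and second variations at an extremal family. Theorems \ref{thm main} and \ref{thm rigidity} are proved in sections \ref{section proof main} and \ref{section proof rigidity}.

\subsection{Walls and corners of a maximal family}\label{section walls}
Let $c$ be a simplex and let $A$ be a maximal $c$-separated family in $\R^n$, $n\ge2$. Constants $C$ may depend on $c$ and $n$. We set $\delta_i=\dist(\cdot,A_i)$ and
\[
S_{ij}=\{\delta_i=\delta_j\}\,,\qquad f_{ij}={\rm sign}(\delta_j-\delta_i)\,\dist(\cdot,S_{ij})\,,\qquad\psi_{ij}=f_{ij}-\frac{d_{ij}}2\,.
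\]
The set $S_{ij}$ is null: at almost every point of it $\nabla\delta_i=\nabla\delta_j$, and this would produce a common point of $A_i$ and $A_j$. The functions $f_{ij}=-f_{ji}$ are $1$-Lipschitz, with $|\nabla f_{ij}|=1$ almost everywhere. On $S_{ij}$ we have $\delta_i=\delta_j\ge d_{ij}/2$, so that $\psi_{ij}\ge0$ on $A_i$. By maximality,
\begin{equation}\label{Ai walls}
A_i=\{\psi_{ij}\ge0\ \text{ for all $j\ne i$}\}\,.
\end{equation}
For $j,k\ne i$ we define
\[
\rho^i_{jk}=\frac{\la c_{ij},c_{ik}\ra}{d_{ij}\,d_{ik}}\,.
\]
Since $c$ is a simplex, $|\rho^i_{jk}|<1$ for $j\ne k$.

Let $u\ge0$ be small. We say that $\nu\in S^{n-1}$ is a \emph{$u$-normal of the wall $ij$ at $x$} if $\psi_{ij}(x)\ge-u$ and $\nu=(x-m)/|x-m|$ for some $m\in S_{ij}$ with $|x-m|\le d_{ij}/2+u$. If $|\psi_{ij}(x)|\le u$ and $\psi_{ij}$ is differentiable at $x$, then $\nabla\psi_{ij}(x)$ is such a normal. The next lemma compares the corners of $A_i$ with those of the model.

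\begin{lemma}\label{lemma corner}
Assume that $\psi_{il}(x)\ge-u$ for every $l\ne i$. If $\nu$ is a $u$-normal of the wall $ij$ at $x$, then
\begin{equation}\label{contact}
\dist(x-d_{ij}\nu,A_j)\le C\,u^{1/4}\,.
\end{equation}
If moreover $\nu'$ is a $u$-normal of the wall $ik$ at $x$, with $k\neq j$, then
\begin{equation}\label{corner}
\nu\cdot\nu'\le\rho^i_{jk}+C\,u^{1/4}\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step one:} We show that $\delta_i(x)\le C\sqrt u$. If $x\notin A_i$, by maximality there are $l\ne i$ and $a\in A_l$ with $|x-a|<d$, where $d=d_{il}$. The segment $[x,a]$ meets $S_{il}$ at a point $m$, and $|x-m|\ge d/2-u$, $|a-m|\ge d/2$. Hence $|a-m|\le d/2+u$ and $|x-(2m-a)|\le2u$. Since $\delta_i(m)=\delta_l(m)$, there is $y\in A_i$ with $|y-m|\le d/2+u$. By the parallelogram law,
\[
|y-(2m-a)|^2=2|y-m|^2+2|a-m|^2-|y-a|^2\le(d+2u)^2-d^2\le Cu\,.
\]
Thus $|x-y|\le C\sqrt u$.

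\emph{Step two:} Let now $d=d_{ij}$, and let $m\in S_{ij}$ be the point that defines $\nu$, so that $\big||x-m|-d/2\big|\le u$. By step one, there is $a_j\in A_j$ with $|a_j-m|=\delta_i(m)\le d/2+C\sqrt u$, and $|a_j-x|\ge d-C\sqrt u$. The parallelogram law gives $|a_j-(2m-x)|^2\le C\sqrt u$, and \eqref{contact} follows. Applying \eqref{contact} to both walls, and using the separation of $A_j$ and $A_k$, we find
\[
|d_{ij}\nu-d_{ik}\nu'|\ge d_{jk}-Cu^{1/4}=|c_{ij}-c_{ik}|-Cu^{1/4}\,.
\]
This is \eqref{corner}.
\end{proof}

Points close to a transversal corner occupy little volume.

\begin{lemma}\label{lemma transversal}
Let $\ell\in(0,1)$. Let $T_u(\ell)$ be the set of points at which the walls $ij$ and $ik$ have $u$-normals $\nu$ and $\nu'$ with $|\nu\cdot\nu'|\le\ell$. Then $\g(T_u(\ell))\le C(\ell)\,u^2$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$, a cube $Q$ of side $\eta$, and unit vectors $e,e'$ with $|e\cdot e'|\le\ell$. Let $T$ be the set of points of $T_u(\ell)\cap Q$ where we can take $|\nu-e|\le\eta$ and $|\nu'-e'|\le\eta$. If $x,y\in T$ and $m$ defines the normal $\nu$ at $x$, then
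\[
|x-m|-2u\le|y-m|\le|x-m|+\nu\cdot(y-x)+C|y-x|^2\,.
\]
Exchanging $x$ and $y$ we obtain $|e\cdot(y-x)|\le2u+C\eta|y-x|$, and the same bound holds for $e'$. If $\eta$ is small in terms of $\ell$, it follows that every two-dimensional plane parallel to $e$ and $e'$ meets $T$ in a set of diameter at most $C(\ell)u$. By Fubini's theorem $T$ has Lebesgue measure at most $C(\ell)u^2$. Finitely many pairs $(e,e')$ are enough to cover $T_u(\ell)\cap Q$. We conclude by summing over a grid of cubes, with the Gaussian weight.
\end{proof}

\subsection{First variation}\label{section first}
Let $\k\in(0,1]$. A maximal $c$-separated family $A$ in $\R^n$, $n\ge2$, with sets of positive volume, is called \emph{$\k$-extremal} if
\[
F_{\k c}(\g(A'))\le F_{\k c}(\g(A))
\]
for every $c$-separated family $A'$ of sets of positive volume, in any dimension. In this section and in the next one, $A$ is $\k$-extremal and $p=\g(A)$. The symbols $\La$, $w$, $M$, $\hat\pi_{ij}$, $\hat L$ are those of Lemma \ref{lemma model} \emph{for the simplex $\k c$}. In particular, $\hat L$ has weights $\hat\pi_{ij}/(\k d_{ij})$. After increasing $C$, inequality \eqref{touching} holds with $p'=\g(A')$ for every $c$-separated family $A'$, since it is trivial when $p'$ is far from $p$.

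For $s=(s_j)_{j\ne i}\in\R^{q-1}$ we set
\[
P_i(s)=\g\big(\{\psi_{ij}\ge-s_j\ \text{ for all $j\ne i$}\}\big)\,,
\]
so that $P_i(0)=p_i$. Fix $i\ne j$, write $d=d_{ij}$, and apply Theorem \ref{thm needles} to $f_{ij}$. For $f_{ji}$ we use the same rays and densities, with the opposite orientation. Let $x_\om=\om(d/2)$. We say that a ray $\om$ is
\begin{itemize}
\item \emph{active} for $(i,j)$, if $d/2\in\overline{I_\om}$, $x_\om\in A_i$, and the left limit of $h_\om$ at $d/2$ is positive;
\item \emph{regular} for $(i,j)$, if it is active, $d/2\in I_\om$, and $\psi_{ik}(x_\om)>0$ for all $k\ne i,j$.
\end{itemize}
We let $b_{ij}(\om)$ be the left limit of $h_\om$ at $d/2$ if $\om$ is active, and $b_{ij}(\om)=0$ otherwise. If $\om$ is active, then $\om(-d/2)\in A_j$ by \eqref{contact} with $u=0$, and so $(-d/2,d/2)\subset I_\om$. Directly from the definitions and \eqref{Ai walls}, \emph{if $\om$ is regular or not active}, then
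\begin{equation}\label{ray limit}
\lim_{(\tau,s)\to(d/2,0)}\ 1_{I_\om}(\tau)\,h_\om(\tau)\prod_{k\ne i,j}1_{\{\psi_{ik}\ge-s_k\}}(\om(\tau))=b_{ij}(\om)\,.
\end{equation}
In the following proof, limits are exchanged with integrals in $\om$ by means of \eqref{domination}.

\begin{proposition}\label{prop first}
Almost every active ray is regular, and
\begin{equation}\label{balance}
w_i\,b_{ij}(\om)=w_j\,b_{ji}(\om)\qquad\text{for $\s$-a.e. $\om$}.
\end{equation}
Moreover, if $\b_{ij}=\int b_{ij}\,d\s$, then
\begin{equation}\label{strict}
P_i(s)-P_i(s')=\sum_{j\ne i}\b_{ij}\,(s_j-s_j')+o(|s-s'|)\qquad\text{as $s,s'\to0$}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step one:} We discard the rays that arrive at a transversal corner. Let $Z$ be the set of active rays such that, for some $k\ne i,j$, the wall $ik$ has a $0$-normal $\nu'\ne-e_\om$ at $x_\om$. By \eqref{corner} we have $|\nu'\cdot e_\om|<1$. Fix $k$ and $\ell<1$, and let $Z'\subset Z$ consist of the rays with $|\nu'\cdot e_\om|\le\ell$ for this $k$. If $\om\in Z'$, $u$ is small and $d/2-u<\tau<d/2$, then $\om(\tau)\in T_u((1+\ell)/2)$. By Lemma \ref{lemma transversal},
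\[
\int_{Z'}d\s(\om)\,\frac1u\int_{d/2-u}^{d/2}h_\om\,d\tau\le C\,u\,.
\]
Letting $u\to0$ we get $\int_{Z'}b_{ij}\,d\s=0$. Hence $\s(Z)=0$.

\emph{Step two:} We show that almost every active ray is regular. Let $\om\notin Z$ be active, and suppose that $\psi_{ik}(x_\om)=0$ for some $k\ne i,j$. Then $x_\om$ has a unique nearest point in $S_{ik}$, and $\nabla\psi_{ik}(x_\om)=-e_\om$. So $\psi_{ik}(\om(\tau))$ is positive for $\tau$ slightly smaller than $d/2$, and negative for $\tau$ slightly larger. By Theorem \ref{thm needles} and \eqref{ray limit}, the right and left derivatives of $P_i$ at $0$ in the variable $s_j$ exist and equal
\[
\b_{ij}^+=\int_{\{\text{active}\}}b_{ij}\,d\s\qquad\text{and}\qquad\b^-_{ij}=\int_{\{\text{regular}\}}b_{ij}\,d\s\,,
\]
respectively. Now apply \eqref{admissible} after replacing $f_{ij}$ by $f_{ij}+t$ and $f_{ji}$ by $f_{ji}-t$, with $t>0$. From \eqref{touching} we obtain $w_i\b_{ij}^+\le w_j\b_{ji}^-$. By symmetry $w_j\b^+_{ji}\le w_i\b^-_{ij}$. Since $\b^-\le\b^+$, all these inequalities are equalities, and the claim follows.

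Thus \eqref{ray limit} holds for almost every ray. To prove \eqref{strict}, it suffices to pass from $s'$ to $s$ one coordinate at a time, computing each increment along the corresponding rays.

\emph{Step three:} We prove \eqref{balance}. Given $\chi\in C^0_c(\R^n)$ and a small $t\in\R$, set
\[
f^{t}(x)=\min_{m\in S_{ij}}\big(|x-m|+t\chi(m)\big)\,.
\]
In the description \eqref{Ai walls} of $A_i$, replace the condition $\psi_{ij}\ge0$ by ``$f_{ij}>0$ and $f^t\ge d/2$''. In that of $A_j$, replace $\psi_{ji}\ge0$ by ``$f_{ji}>0$ and $f^{-t}\ge d/2$''. A segment $[x,y]$ joining the two new sets meets $S_{ij}$ at some point $m$, so
\[
|x-y|=|x-m|+|m-y|\ge f^t(x)+f^{-t}(y)\ge d\,.
\]
The other walls are unchanged, and hence the new family is $c$-separated.

We have $\big|f^t-|f_{ij}|\big|\le|t|\sup|\chi|$ everywhere. If $\om$ is regular, then $m_\om$ is the unique nearest point of $x_\om$ in $S_{ij}$, and therefore
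\[
f^t(\om(\tau))=\tau+t\chi(m_\om)+o(t)\qquad\text{as $(\tau,t)\to(d/2,0)$}.
\]
By \eqref{ray limit}, the volume of the $i$-th set has derivative $\int\chi(m_\om)\,b_{ij}\,d\s$ at $t=0$. Similarly, that of the $j$-th set has derivative $-\int\chi(m_\om)\,b_{ji}\,d\s$. Using \eqref{touching} for both signs of $t$, we find
\[
\int\chi(m_\om)\,(w_ib_{ij}-w_jb_{ji})\,d\s=0\,.
\]
A ray which is active for $(i,j)$ or $(j,i)$ has $0\in I_\om$, and is thus determined by $m_\om$. Since $\chi$ is arbitrary, \eqref{balance} follows.
\end{proof}

We define the \emph{contact measures} and their masses by
\[
\Pi_{ij}=w_i\,b_{ij}\,\s=w_j\,b_{ji}\,\s\,,\qquad\pi_{ij}=\pi_{ji}=w_i\,\b_{ij}\,,
\]
and we let $L$ be the Laplacian with weights $\pi_{ij}/d_{ij}$. If $c(s)$ is a smooth path of simplices with $c(0)=c$, then the sets
\[
A^s_i=\{f_{ij}\ge d_{ij}(s)/2\ \text{ for all $j\ne i$}\}
\]
are $c(s)$-separated by \eqref{admissible}. Lemma \ref{lemma model}(a) and \eqref{strict} give
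\begin{equation}\label{vary simplex}
\frac d{ds}\bigg|_{s=0}\log F_{\k c(s)}(\g(A^s))=\frac1{\La M}\sum_{i<j}\big(\k\La\,\hat\pi_{ij}-\pi_{ij}\big)\,\dot d_{ij}\,.
\end{equation}

\subsection{Second variation}\label{section second}
Let $Y$ be a standard Gaussian vector in $\R^{q-1}$, and set
\[
Z_{ij}(Y)=\frac{\la c_{ij},Y\ra}{d_{ij}}=-Z_{ji}(Y)\,,\qquad Z_i=(Z_{ij})_{j\ne i}\,.
\]
Then $Z_i$ is a non-degenerate Gaussian vector with covariance matrix $(\rho^i_{jk})$. We now estimate the effect of displacing all the walls by this noise.

\begin{proposition}\label{prop noise}
As $t\to0^+$,
\[
\sum_iw_i\,\E\,P_i(\sqrt t\,Z_i)\ge w\cdot p+\frac t2\sum_{i<j}d_{ij}\,\pi_{ij}-o(t)\,.
\]
\end{proposition}

\begin{proof}
\emph{Overview:} We differentiate in $t$, and split the derivative into terms carried by the corners and terms carried by the walls. The corner terms are asymptotically non-negative. The terms coming from the two sides of each wall are then added together by means of \eqref{balance}.

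\emph{Step one:} Fix $i$, write $\psi_i=(\psi_{ij})_{j\ne i}$, and define
\[
\Gamma_t(s)=\P\big(s_j+\sqrt t\,Z_{ij}\ge0\ \text{ for all $j\ne i$}\big)\,,\qquad g_i(t)=\E\,P_i(\sqrt t\,Z_i)=\int_{\R^n}\Gamma_t(\psi_i)\,d\g\,.
\]
By \eqref{strict}, $g_i(t)\to p_i$ as $t\to0$. The function $\Gamma_t$ solves $2\pa_t\Gamma_t=\sum_{j,k}\rho^i_{jk}\pa_{jk}\Gamma_t$. Since $|\nabla\psi_{ij}|=1$ almost everywhere, the chain rule gives
\begin{equation}\label{split}
\begin{split}
2g_i'(t)={}&\sum_j\int\nabla\big[\pa_j\Gamma_t(\psi_i)\big]\cdot\nabla\psi_{ij}\,d\g\\
&+\sum_{j\ne k}\int\big(\rho^i_{jk}-\nabla\psi_{ij}\cdot\nabla\psi_{ik}\big)\,\pa_{jk}\Gamma_t(\psi_i)\,d\g\,.
\end{split}
\end{equation}
We call \emph{negligible} a quantity that is uniformly $O(t^N)$ for every $N$.

\emph{Step two:} We estimate the second sum in \eqref{split}. Let $j\ne k$ and $u=t^{5/11}$. The derivative $\pa_{jk}\Gamma_t(s)$ is the integral of the density of $\sqrt t\,Z_i$ over the set
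\[
\{v:v_j=-s_j,\ v_k=-s_k,\ v_l\ge-s_l\text{ for $l\ne j,k$}\}\,.
\]
Thus $0\le\pa_{jk}\Gamma_t\le C/t$, and $\pa_{jk}\Gamma_t(s)$ is negligible unless
\[
|s_j|\le u\,,\qquad|s_k|\le u\,,\qquad\min_ls_l\ge-u\,.
\]
At almost every point $x$ such that $s=\psi_i(x)$ satisfies these conditions, Lemma \ref{lemma corner} gives $\nabla\psi_{ij}\cdot\nabla\psi_{ik}\le\rho^i_{jk}+Cu^{1/4}$. If in addition the integrand is negative at $x$, and $t$ is small, then $x\in T_u(\ell)$ with $\ell=(1+|\rho^i_{jk}|)/2$. By Lemma \ref{lemma transversal}, up to a negligible error, the integral is at least
\[
-C\,u^{1/4}\,t^{-1}\,u^2=-C\,t^{1/44}\,.
\]

\emph{Step three:} We estimate the $j$-th term of the first sum in \eqref{split}. Let $d=d_{ij}$. Choose a smooth $\chi:\R\to[0,1]$, supported in $(-d/4,d/4)$ and equal to $1$ on $[-d/8,d/8]$. Up to a negligible error we may replace $\pa_j\Gamma_t(\psi_i)$ with the non-negative Lipschitz function
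\[
k_t=\chi(\psi_{ij})\,\pa_j\Gamma_t(\psi_i)\,.
\]
Observe that
\[
\pa_j\Gamma_t(s)=\frac1{\sqrt t}\,\vphi\Big(\frac{s_j}{\sqrt t}\Big)\ \P\Big(s_k+\sqrt t\,Z_{ik}\ge0\ \text{ for all $k\ne i,j$}\ \Big|\ \sqrt t\,Z_{ij}=-s_j\Big)\,,
\]
and that $\psi_{ij}(\om(\tau))=\tau-d/2$ on $I_\om$. Hence $\int_{I_\om}k_t(\om(\tau))\,d\tau\le1$. On regular rays and on non-active rays, and thus for almost every $\om$, we have
\begin{equation}\label{delta}
k_t(\om(\tau))\,h_\om(\tau)\,1_{I_\om}(\tau)\,d\tau\ \rightharpoonup\ b_{ij}(\om)\,\delta_{d/2}\qquad\text{as $t\to0$}.
\end{equation}
We integrate by parts on each ray. The boundary term at the left end vanishes because of $\chi$, and the one at the right end is non-negative. Therefore
\[
\int\nabla k_t\cdot\nabla\psi_{ij}\,d\g\ge\int d\s(\om)\int_{I_\om}k_t(\om(\tau))\,h_\om(\tau)\,(-\log h_\om)'(\tau)\,d\tau\,.
\]
By \eqref{domination} the inner integral is at least $-CH(\om)$. By \eqref{delta} and \eqref{domination}, it converges to $b_{ij}(\om)(-\log h_\om)'(d/2)$ on regular rays, and has a non-negative lower limit on non-active rays. Fatou's lemma yields
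\[
\liminf_{t\to0}\ w_i\int\nabla k_t\cdot\nabla\psi_{ij}\,d\g\ge\int(-\log h_\om)'(d/2)\,d\Pi_{ij}(\om)\,,
\]
where the right-hand side belongs to $(-\infty,+\infty]$.

\emph{Step four:} The wall $ji$ has the same contact measure, by \eqref{balance}, and the opposite orientation. By \eqref{needle concavity}, the contributions of the walls $ij$ and $ji$ add up to at least
\[
\int\Big[(\log h_\om)'(-d_{ij}/2)-(\log h_\om)'(d_{ij}/2)\Big]\,d\Pi_{ij}(\om)\ge d_{ij}\,\pi_{ij}\,.
\]
Thus $\liminf_{t\to0}2\sum_iw_i\,g_i'(t)\ge\sum_{i<j}d_{ij}\pi_{ij}$, and we conclude by integrating in $t$.
\end{proof}

\begin{proposition}\label{prop second}
We have $L\le\La^{-1}L\hat L^{-1}L$.
\end{proposition}

\begin{proof}
Since $c$ is a simplex, it suffices to test the inequality on vectors of the form $\a_i=\la c_i,\theta\ra$, with $\theta\in\R^{q-1}$ and $|\theta|=1$. Set
\[
\eta_{ij}=\frac{d_{ij}^2-\a_{ij}^2}{4\,d_{ij}}\ge0\,,\qquad\eta_i=(\eta_{ij})_{j\ne i}\,.
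\]
For $r\in\R$ and $t\in(0,1)$ we consider the sets
\[
A_i^{r,t}=\Big\{(x,y)\in\R^n\times\theta^\perp:\psi_{ij}(x)+\sqrt t\,Z_{ij}(y+r\theta)\ge t\,\eta_{ij}\ \text{ for all $j\ne i$}\Big\}\,.
\]
The functions $f_{ij}(x)+\sqrt t\,Z_{ij}(y+r\theta)$ are antisymmetric in $(i,j)$. Their Lipschitz constants in $(x,y)$ are at most
\[
\sqrt{1+t\,\big(1-\a_{ij}^2/d_{ij}^2\big)}\le\frac{d_{ij}/2+t\,\eta_{ij}}{d_{ij}/2}\,.
\]
By \eqref{admissible}, the family $A^{r,t}$ is $c$-separated. Let $p^{r,t}=\g(A^{r,t})$.

Since $P_i$ is bounded, \eqref{strict} implies $|P_i(s)-P_i(0)|\le C|s|$ for all $s$. Thus $|p^{r,t}-p|\le C\sqrt t\,(1+|r|)$. For fixed $r$, \eqref{strict} also gives
\[
w_i\,(p_i^{r,t}-p_i)=\sqrt t\,r\sum_{j\ne i}\pi_{ij}\frac{\a_{ij}}{d_{ij}}+o(\sqrt t)=\sqrt t\,r\,(L\a)_i+o(\sqrt t)\,.
\]
We apply \eqref{touching} to $p^{r,t}$ and integrate against $\vphi(r)\,dr$. By dominated convergence,
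\begin{equation}\label{upper}
\int_\R w\cdot(p^{r,t}-p)\,\vphi(r)\,dr\le\frac t{2\La}\,\la L\a,\hat L^{-1}L\a\ra+o(t)\,.
\end{equation}

On the other hand, integrating in $r$ restores the full noise $Y$. Using \eqref{strict} on the event $|Y|\le t^{-1/4}$, whose complement has probability $o(t)$, we find
\[
\int_\R p_i^{r,t}\,\vphi(r)\,dr=\E\,P_i(\sqrt t\,Z_i-t\eta_i)=\E\,P_i(\sqrt t\,Z_i)-t\sum_{j\ne i}\b_{ij}\eta_{ij}+o(t)\,.
\]
Moreover,
\[
\sum_i\sum_{j\ne i}w_i\,\b_{ij}\,\eta_{ij}=\frac12\sum_{i<j}d_{ij}\pi_{ij}-\frac12\la\a,L\a\ra\,.
\]
By Proposition \ref{prop noise}, the left-hand side of \eqref{upper} is then at least $\frac t2\la\a,L\a\ra-o(t)$. Letting $t\to0$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}\label{section proof main}

\begin{proof}[Proof of Theorem \ref{thm main}]
\emph{Overview:} We prove \eqref{F le 1} by induction on $q$. For $q=1$ it reads $\g(A_1)\le1$. Let $q\ge2$, and suppose that \eqref{F le 1} holds for fewer than $q$ sets but fails for $q$ sets. By Lemma \ref{lemma dimension} and the continuity of $F$, there are $\k\in(0,1)$, a simplex $c^0$, and a $c^0$-separated family $A^0$ in $\R^q$, such that
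\[
2\eta:=\log F_{\k c^0}(\g(A^0))>0\,.
\]
We shall maximize a penalized version of this quantity over both the sets and the simplex, and show that a maximizer cannot exist.

\emph{Step one:} Let $c^h$ be simplices, and let $A^h$ be $c^h$-separated families of closed subsets of $\R^q$ with positive volumes $p^h$. Assume that $\log F_{\k c^h}(p^h)\ge\eta/2$ for every $h$. We claim that the numbers $p_i^h$ are bounded away from zero, and that the simplices $c^h$ are bounded up to translations.

We drop the index $h$. Let $x_i$ be a point of $A_i$ of least norm. Then $p_i\le\g(\{|x|\ge|x_i|\})\le Ce^{-\k|x_i|^2/2}$. The map $x_i\mapsto c_i$ is $1$-Lipschitz, so by Kirszbraun's theorem \cite[2.10.43]{Federer} it extends to the origin. After translating $c$, we thus have
\begin{equation}\label{kirszbraun}
\k\,|c_i|^2\le\k\,|x_i|^2\le2\log(C/p_i)\,.
\end{equation}
It remains to bound the $p_i$ from below. If this fails, then along a subsequence there is a proper subset $U$ of $\{1,\dots,q\}$ such that $p_i$ is bounded away from zero for $i\in U$, and $p_i\to0$ for $i\notin U$. For $i\notin U$ we set $w_i=p_i^{-\sqrt\k}$. Then $w_ip_i\to0$. By \eqref{kirszbraun}, and since $\sqrt\k>\k$, we also have
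\[
w_i\,\vphi(x+\k c_i)\to\infty\qquad\text{locally uniformly in $x$}.
\]
If $U=\emptyset$, then $M_{\k c}(w)\to\infty$ and $F_{\k c}(p)\to0$, a contradiction.

Suppose that $U\ne\emptyset$. The sets $(A_i)_{i\in U}$ are separated with respect to $\k c_U=(\k c_i)_{i\in U}$. By the induction hypothesis there are weights $w_U=(w_i)_{i\in U}$, with largest entry $1$, such that
\[
\sum_{i\in U}w_ip_i\le M_{\k c_U}(w_U)\,.
\]
In particular $M_{\k c_U}(w_U)$ is bounded away from zero. By \eqref{kirszbraun} the points $c_i$, $i\in U$, are bounded, and so $M_{\k c}(w)\ge M_{\k c_U}(w_U)-o(1)$. Hence $\limsup F_{\k c}(p)\le1$, again a contradiction.

\emph{Step two:} We construct a maximizer. Let
\[
\lambda(c)=\min\Big\{\Big|\sum_i\xi_ic_i\Big|:\xi\in\V,\ |\xi|=1\Big\}\,,
\]
which is positive exactly when $c$ is a simplex. For $\e>0$, consider
\[
\mathcal G(c,A)=\log F_{\k c}(\g(A))+\e\,\log\min\{1,\lambda(c)\}\,,
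\]
where $c$ is a simplex and $A$ is a $c$-separated family of closed subsets of $\R^q$ of positive volume. We fix $\e$ so small that
\begin{equation}\label{choice eps}
\sup\mathcal G\ge\eta\,,\qquad\e<(\k^{-2}-1)\,\eta\,.
\end{equation}
Step one applies to a maximizing sequence. Along it $F_{\k c}(\g(A))\le1/M_{\k c}(1,\dots,1)$ is therefore bounded, and so $\lambda(c)$ is bounded away from zero. A subsequence of the simplices converges to a simplex, and a further subsequence of the sets converges in the sense of Kuratowski. Separation passes to the limit, and Gaussian volume is upper semicontinuous. Since $F$ is continuous and increasing in $p$, we obtain a maximizer $(c,A)$, and we can take $A$ maximal. By Lemma \ref{lemma dimension}, $A$ is $\k$-extremal. Moreover $\log\La\ge\eta$.

\emph{Step three:} We show that $L\ge\La\hat L$. Given a unit vector $\theta$, let $\a_i=\la c_i,\theta\ra$ and $c_i(s)=c_i+s\a_i\theta$. Then $\dot d_{ij}=\a_{ij}^2/d_{ij}$, and $\lambda(c(s))\ge\lambda(c)$ for $s\ge0$. By \eqref{vary simplex} and the maximality of $\mathcal G(c,A)$,
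\[
\k^2\La\,\la\a,\hat L\a\ra-\la\a,L\a\ra\le0\,.
\]
Hence $L$ is invertible on $\V$; that is, the graph with edges $\{\pi_{ij}>0\}$ is connected. Proposition \ref{prop second} now gives $L^{-1}\le(\La\hat L)^{-1}$, which is our claim. We test it on the vectors $\a$ obtained when $\theta$ runs over an orthonormal basis. Summing, we get
\begin{equation}\label{trace}
\sum_{i<j}\pi_{ij}\,d_{ij}\ge\frac\La\k\sum_{i<j}\hat\pi_{ij}\,d_{ij}\,.
\end{equation}

\emph{Step four:} Finally, we take $c(s)=(1-s)c$. For $s\ge0$ the penalization in $\mathcal G$ decreases by at most $-\e\log(1-s)$. By \eqref{vary simplex}, \eqref{trace} and Lemma \ref{lemma model}(c),
\[
\e\ge\frac1{\La M}\sum_{i<j}\big(\pi_{ij}-\k\La\hat\pi_{ij}\big)\,d_{ij}\ge\frac{\k^{-2}-1}M\sum_{i<j}\hat\pi_{ij}\,\k d_{ij}\ge(\k^{-2}-1)\log\La\,.
\]
Since $\log\La\ge\eta$, this contradicts \eqref{choice eps}.
\end{proof}

\subsection{Proof of Theorem \ref{thm rigidity}}\label{section proof rigidity}

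\begin{proof}[Proof of Theorem \ref{thm rigidity}]
It is clear that (ii) implies (i). Assume (i). If $n=1$, we replace each $A_i$ with $A_i\times\R$; the conclusion for these cylinders gives (ii) for the original sets. So let $n\ge2$.

\emph{Step one:} We identify the contact masses. Choose $w$ with $z(w)=z$. By \eqref{gradient M} and the concavity and homogeneity of $M_c$, the vector $p=(\g(K_i(z)))_i$ satisfies $F_c(p)=1$, with minimizer $w$. Since $F_c$ is strictly increasing, \eqref{F le 1} shows that $\g(A)=p$. The same is true for a maximal family containing $A$. We may thus assume that $A$ is maximal, and then it is $1$-extremal with $\La=1$.

By \eqref{F le 1}, the derivative in \eqref{vary simplex} vanishes along every path of simplices. The edge lengths of a simplex can be varied independently, and hence
\[
\pi_{ij}=\hat\pi_{ij}>0\quad\text{for all $i\ne j$}\,,\qquad L=\hat L\,.
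\]

\emph{Step two:} We show that each wall has a constant normal. Let $X\in C^1(\R^n;\R^n)$ have bounded gradient. In the notation of Proposition \ref{prop noise},
\[
\int\Gamma_t(\psi_i)\,\Div(\vphi X)\,dx=-\sum_{j\ne i}\int\pa_j\Gamma_t(\psi_i)\,X\cdot\nabla\psi_{ij}\,d\g\,.
\]
Letting $t\to0$, and using \eqref{delta} and \eqref{domination}, we obtain
\begin{equation}\label{gauss green}
w_i\int_{A_i}\Div(\vphi X)\,dx=-\sum_{j\ne i}\int X(x_\om)\cdot e_\om\,d\Pi_{ij}(\om)\,,
\end{equation}
where the rays in the $j$-th term are oriented by $f_{ij}$.

Fix $\theta\in\R^n$, and let $p_i(s)=\g(A_i-s\theta)$. We apply \eqref{gauss green} with $X=\theta$ and with $X=(x\cdot\theta)\theta$, and we recall that $\om(d_{ij}/2)-\om(-d_{ij}/2)=d_{ij}e_\om$. This gives
\[
\zeta_i:=w_i\,\dot p_i(0)=\sum_{j\ne i}\int e_\om\cdot\theta\,d\Pi_{ij}\,,\qquad
w\cdot\ddot p(0)=\sum_{i<j}d_{ij}\int(e_\om\cdot\theta)^2\,d\Pi_{ij}\,.
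\]
Note that $\zeta\in\V$. Translations preserve separation, so \eqref{touching} gives $w\cdot\ddot p(0)\le\la\zeta,L^{-1}\zeta\ra$. Setting $\xi=L^{-1}\zeta$ and expanding the square, we find
\[
\sum_{i<j}\frac1{d_{ij}}\int\big(d_{ij}\,e_\om\cdot\theta-\xi_{ij}\big)^2\,d\Pi_{ij}=w\cdot\ddot p(0)-\la\zeta,L^{-1}\zeta\ra\le0\,.
\]
Letting $\theta$ run over a basis, we obtain points $c_1',\dots,c_q'\in\R^n$ such that $d_{ij}e_\om=c_i'-c_j'$ for $\Pi_{ij}$-a.e. $\om$. Since $\pi_{ij}>0$, we have $|c_i'-c_j'|=d_{ij}$ for all $i\ne j$. Thus $n\ge q-1$. After an orthogonal transformation, and regarding $\R^{q-1}$ as a subspace of $\R^n$, we have $c_i'-c_j'=c_{ij}$.

\emph{Step three:} We locate the walls. Let $\mu_{ij}$ be the image of $\Pi_{ij}$ under $\om\mapsto x_\om$. By \eqref{gauss green}, $A_i$ has locally finite perimeter and
\begin{equation}\label{derivative Ai}
w_i\,\vphi\,D1_{A_i}=\sum_{j\ne i}\frac{c_{ij}}{d_{ij}}\,\mu_{ij}\,.
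\end{equation}
For fixed $i$ the measures $\mu_{ij}$ are mutually singular, because almost every active ray is regular. By De Giorgi's structure theorem \cite{Maggi}, $\mu_{ij}$ is the restriction of $w_i\vphi\,\H^{n-1}$ to a subset of $\pa^*A_i$. On the other hand, $\mu_{ij}$ is the translate of $\mu_{ji}$ by $c_{ij}$. Comparing the densities with respect to $\H^{n-1}$, we get
\[
w_i\,\vphi(x)=w_j\,\vphi(x-c_{ij})\qquad\text{for $\mu_{ij}$-a.e. $x$}.
\]
This is the equation of the hyperplane containing the facet of $K_i(z)\times\R^{n-q+1}$ with inner normal $c_{ij}/d_{ij}$.

For fixed $i$, these $q-1$ hyperplanes have independent normals and divide $\R^n$ into $2^{q-1}$ chambers. By \eqref{derivative Ai}, $1_{A_i}$ is almost everywhere constant on each chamber, and it does not decrease when we cross the $j$-th hyperplane in the direction $c_{ij}$. Since $A_i$ has positive volume, it contains the chamber $K_i(z)\times\R^{n-q+1}$ up to a null set. The two sets have the same Gaussian volume, and (ii) follows.
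\end{proof}

\section{Some further consequences}

We first remove the assumption of affine independence. The statement is best phrased in terms of partitions.

\begin{theorem}\label{thm general}
Let $c_1,\dots,c_q$ be distinct points of $\R^N$, and let $A$ be $c$-separated in $\R^n$. For every Borel partition $\{\Omega_i\}_{i=1}^q$ of $\R^N$ there is an index $i$ with
\[
\g(A_i)\le\g(\Omega_i+c_i)\,.
\]
This is sharp: if $w\in(0,\infty)^q$ and $\Omega_i$ is the set where $w_i\vphi(x+c_i)$ is least, with ties broken arbitrarily, then the sets $\Omega_i+c_i$ are themselves $c$-separated.
\end{theorem}

\begin{proof}
We may assume that all the volumes $\g(A_i)$ are positive. The points $c_i^\e=((1-\e)c_i,\e e_i)\in\R^{N+q}$ are affinely independent, and $A$ is $c^\e$-separated for small $\e>0$. By \eqref{F le 1} and continuity, $F_c(\g(A))\le1$. Hence, for some $w\in(0,\infty)^q$,
\begin{equation}\label{partition form}
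\sum_iw_i\,\g(A_i)\le M_c(w)\le\sum_iw_i\int_{\Omega_i}\vphi(x+c_i)\,dx=\sum_iw_i\,\g(\Omega_i+c_i)\,.
\end{equation}
This proves the first assertion. For the second, note that $\la c_{ij},x-y\ra\ge0$ whenever $x\in\Omega_i$ and $y\in\Omega_j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor equal}]
We may assume that all the volumes are positive. Let $c$ be a regular simplex with edge $r$, centered at the origin. The function $z\mapsto\prod_i\g(K_i(z))$ is log-concave by Pr\'ekopa's theorem, and is invariant under the symmetries of $c$. It is therefore largest at $z=0$. If $Y_1,\dots,Y_q$ are independent standard Gaussian variables, then
\[
\g(K_i(0))=\P\Big(Y_1-\frac r{\sqrt2}\ge Y_j\ \text{ for all $j\ge2$}\Big)=\int_\R\Phi\Big(t-\frac r{\sqrt2}\Big)^{q-1}\vphi(t)\,dt\,.
\]
The inequality follows from Theorem \ref{thm main}. In case of equality, all the inequalities \eqref{main inequality} are equalities, and Theorem \ref{thm rigidity} gives $n\ge q-1$. Conversely, if $n\ge q-1$, the cylinders over the sets $K_i(0)$ give equality.
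\end{proof}

\begin{proof}[Proof of Theorem \ref{thm tensions}]
Consider the map $z\mapsto(\g(C_i+z))_i$ into the open simplex of positive vectors with sum one. Its differential is, up to a linear change of variables, a Laplacian with positive weights. The map is also proper, since $\min_i\g(C_i+z)\to0$ as $|z|\to\infty$. It is therefore a diffeomorphism. Let $v_i=\g(E_i)$, and let $\Omega_i=C_i+z$ have the same volumes. By the divergence theorem,
\begin{equation}\label{model energy}
P_c(\Omega)=\sum_i\int_{\Omega_i}\la c_i,x\ra\,d\g(x)\,.
\end{equation}

\emph{Step one:} We assume that $E$ is polyhedral, that is, each $E_i$ is a union of cells of a finite arrangement of hyperplanes. Let $\Sigma$ be the union of the intersections of pairs of these hyperplanes, and let $a_{ij}$ be the integral of $\vphi$ over the interface between $E_i$ and $E_j$. There is $R>0$ such that, for small $r$, every ball of radius $r\max d_{ij}$ centered at distance at least $Rr$ from $\Sigma$ meets at most one of the hyperplanes. Consequently, the sets
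\[
A_i^r=\Big\{x\in E_i:\dist(x,\Sigma)\ge Rr\,,\ \dist(x,E_j)\ge\frac{r\,d_{ij}}2\ \text{ for all $j\ne i$}\Big\}
\]
are $rc$-separated. We have
\[
\g(A_i^r)=v_i-\frac r2\sum_{j\ne i}d_{ij}\,a_{ij}+o(r)\,,\qquad\g(\Omega_i+rc_i)=v_i-r\int_{\Omega_i}\la c_i,x\ra\,d\g+o(r)\,.
\]
Let $w^r$, with largest entry $1$, satisfy \eqref{partition form} for $A^r$ and $rc$. Since $w^r\cdot\g(A^r)\le M_{rc}(w^r)\le\min_iw_i^r$, and $\g(A^r)$ tends to a positive vector with sum one, we have $w^r\to(1,\dots,1)$. We subtract $w^r\cdot v$ from \eqref{partition form}, divide by $r$, and let $r\to0$. By \eqref{model energy}, this gives $P_c(E)\ge P_c(\Omega)$.

\emph{Step two:} Let $E$ be arbitrary, with $P_c(E)<\infty$. Assigning the exterior of a large ball to $E_1$ changes the volumes, and increases the energy, by arbitrarily small amounts. The resulting partition has finite Euclidean perimeter. By the density theorem of Braides, Conti and Garroni \cite{BCG}, it can be approximated by polyhedral partitions with convergence of the volumes and of the energy $P_c$. Since $P_c(\Omega)$ depends continuously on $v$, the conclusion follows from step one.
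\end{proof}

\end{document}
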